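\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}

\title[Four-dimensional semicomplete vector fields]{Separatrices and Second Jets of Four-Dimensional Semicomplete Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
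\begin{document}
\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}
We answer a question of Ghys on the order of vanishing of semicomplete vector fields, in ambient dimension at most four. The answer comes from the existence of a separatrix. We first find a valuation that behaves like a trajectory tending to the singular point. We then use that the solutions are single-valued to turn this valuation into an analytic curve.

Let $X=\sum_{i=1}^nX_i\,\partial/\partial z_i$ be a germ of holomorphic vector field with an isolated zero at the origin of $\C^n$. Our main result is the following.

\begin{theorem}[Separatrix]\label{th:sep}
If $n\leq 4$ and $X$ is semicomplete, then $X$ has a separatrix.
\end{theorem}

A {\em separatrix} is a germ of invariant analytic curve through the origin. The germ $X$ is {\em semicomplete} \cite{Reb} if it has a representative on an open set $U$ with the following property: the solution through each point of $U$ is a holomorphic map on a domain of $\C$, and it leaves every compact subset of $U$ at the boundary of that domain. A solution along a path of times cannot reach this boundary. This gives the only consequence of semicompleteness that we use:
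\begin{quote}
(S) If $t:[a,b]\to\C$ is a closed $C^1$ path and $Z:[a,b]\to U$ satisfies $dZ=X(Z)\,dt$, then $Z(a)=Z(b)$.
\end{quote}
All the germs of a complete vector field on a complex manifold are semicomplete. Along with Theorem \ref{th:sep} we obtain

\begin{theorem}[Second jet]\label{th:jet}
If $n\leq4$ and $X$ is semicomplete, then the second jet of $X$ at the origin is not zero. In particular, a holomorphic vector field on a compact complex manifold of dimension at most four has order at most two at each isolated zero.
\end{theorem}

The bound is attained by $\sum z_i^2\,\partial/\partial z_i$ on $({\mathbb P}^1)^n$.

Ghys asked whether the conclusion of Theorem \ref{th:jet} holds in every dimension. See \cite{RR3,Rei} for this problem and for the related one on separatrices. Rebelo \cite{Reb} solved it for $n\leq 2$ by means of the Camacho--Sad theorem \cite{CS}, and the two-dimensional germs are classified in \cite{GR}. For $n=3$ there are vector fields without separatrices \cite{GL}. In this dimension Rebelo and Reis \cite{RR1} obtain the bound on compact manifolds that carry a second vector field, and in \cite{RR2} they sharpen for semicomplete fields the resolution theorems of \cite{Pan,MP}. We do not use any reduction of singularities of vector fields. Theorem \ref{th:sep} needs a non-singular ambient space, as Guillot's examples on singular surfaces show \cite{Gui}. Our proof does not cover $n\geq5$, and we leave both questions open there.

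Here is the plan of the proof. Suppose that $DX(0)$ is not nilpotent, and let $\lambda$ be an eigenvalue of largest modulus. No $j\lambda$ with $j\geq2$ is an eigenvalue, so the classical convergent solution $\sum_{j\geq1}a_je^{j\lambda t}$ gives a separatrix. The case $n=1$ is elementary \cite{Reb}. Thus {\em we assume from now on that $n\geq2$ and that $DX(0)$ is nilpotent}.

Put $\cO=\C\{z_1,\ldots,z_n\}$, with maximal ideal $\cM$. Let $\Ad(z)$ be the adjugate matrix of $DX(z)$ and let
$$c=\operatorname{trace}\Ad\in\cM$$
be the $(n-1)$-th elementary symmetric function of the eigenvalues of $DX$. In a valued field, $f\equiv g$ means that $f-g$ has positive value.

\begin{definition}\label{def:radial}
A {\em radial valuation} of $X$ consists of
\begin{enumerate}
\item a prime ideal $\fp\subset\cO$ with $X\fp\subset\fp$;
\item a valuation $\nu$ of the fraction field $K$ of $\cO/\fp$, non-negative on $\cO/\fp$ and with residue field $\C$;
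\item a non-decreasing homomorphism $m$ from the value group to $\R$;
\item an element $\tau\in K$.
\end{enumerate}
Writing $m(f)=m(\nu(f))$ and $m(0)=\infty$, we require that $m(z_i)>0$ for all $i$, that $m(\tau)=-1$, and that
\begin{equation}\label{eq:radial}
\tau\,Xf/f\equiv-m(f)\qquad\mbox{for all }f\in K^*.
\end{equation}
\end{definition}

One should think of $\tau$ as the time and of $f$ as decaying like $\tau^{-m(f)}$. Condition (\ref{eq:radial}) is a weak form of l'H\^opital's rule, in the spirit of \cite{Ros,For}. Part 1 holds in any dimension and does not use semicompleteness. We prove there

\begin{theorem}\label{th:val}
There is a radial valuation of $X$ such that $m(c)>1/2$.
\end{theorem}

To do it we compare the topological degree of $X$ with that of outward pointing fields built on log resolutions. Degree arguments were used to find real trajectories by Brunella \cite{Bru}. The passage to a valuation is a compactness argument of Zariski's type \cite{Zar}. The main point is that the valuations with $m(c)\leq1/2$ stay close to a polar curve, and they account for too small a part of the degree.

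In Part 2 we construct true solutions over closed loops of times, and we deduce

\begin{theorem}\label{th:int}
Assume that $n\leq4$ and that $X$ is semicomplete. Consider a radial valuation with $m(c)>1/2$. Then $m(K^*)=\Z$, and $m(Xf-e)\neq1$ for all $f\in K$ and $e\in\C$.
\end{theorem}

The valuation may have any rank. We replace it by Puiseux expansions in a small parameter by means of Scanlon's transfer theorem \cite{Sca,ADH}. The obstruction to realizing these expansions along a loop is the Stokes phenomenon. For $n\leq4$ the inequality $m(c)>1/2$ removes it.

In Part 3 we get from Theorem \ref{th:int} a formal solution in powers of $1/t$, and then a convergent one. The analytic steps use the classical method of integration along progressive paths \cite{Was}. Asymptotic solutions were already tested against semicompleteness in \cite{RR2}.

\part{Existence of radial valuations}
In this part $n\geq2$ is arbitrary. We use the maximum norm and we put $r=|z|$. For each ideal $I\subset\cO$ of finite codimension we fix generators $f_1,\ldots,f_p$, taking $z_1,\ldots,z_n$ for $\cM$. We put
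$$|I|=\max_i|f_i|,\qquad w_I=\log|I|/\log r .$$
The function $w_I$ is bounded near the origin, because $I$ contains a power of $\cM$. By an {\em ultrafilter} we mean an ultrafilter on $\C^n\setminus\{0\}$ converging to the origin.

\section{Radial ultrafilters}
\begin{definition}
An ultrafilter $\cU$ is {\em radial} if there is a complex valued function $\lambda(z)$ such that
\begin{equation}\label{eq:ultra}
Xf=\lambda\,\bigl(w_If+o(|I|)\bigr)\quad\mbox{along }\cU,
\end{equation}
for every ideal $I$ of finite codimension and every $f\in I$. It is {\em polar} if $|X|=o(|c|^2)$ along $\cU$.
\end{definition}

Theorem \ref{th:val} follows from the next statement, which is proved in Section \ref{sec:polar}.

\begin{proposition}\label{pro:ultra}
There is a radial ultrafilter that is not polar.
\end{proposition}

\subsection{The valuation of a radial ultrafilter}
Let us deduce Theorem \ref{th:val}. Take $\cU$ as in Proposition \ref{pro:ultra}. Equation (\ref{eq:ultra}) for $I=\cM$ gives $X=\lambda(z+o(r))$. Hence $|\lambda|\sim|X|/r$, and $\lambda$ is bounded. Put
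$$w(f)=\lim_{\cU}\ \log|f|/\log r\in[0,\infty],\qquad \fp=\{f\in\cO;\ w(f)=\infty\}.$$
Then $\fp$ is a prime ideal. Apply (\ref{eq:ultra}) to $I=(f)+\cM^k$. If $f\in\fp$ we get $Xf=O(r^k)$ for all $k$, so $Xf\in\fp$. If $f\notin\fp$ we take $k>w(f)$ and we get
\begin{equation}\label{eq:weight}
Xf=\lambda f\,\bigl(w(f)+o(1)\bigr).
\end{equation}
Each element of $K$ has a well defined limit in ${\mathbb P}^1$ along $\cU$. Those with finite limit form a valuation ring with residue field $\C$. Call $\nu$ its valuation. The function $w$ extends to $K$ and is non-negative on this ring. Hence it induces a non-decreasing homomorphism on the value group.

The number $q=w(\lambda)$ is finite, since the zero of $X$ is isolated. Let $\ell$ be a coordinate with $|\ell|=r$ along $\cU$. All the $X^j\ell$ belong to $\cM$, so (\ref{eq:weight}) gives by induction $w(X^j\ell)=1+jq$. Since $DX(0)$ is nilpotent we have $X^n\ell\in\cM^2$, and thus $q>0$. Put
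$$m=w/q,\qquad\tau=-\ell/(q\,X\ell).$$
By (\ref{eq:weight}) these data form a radial valuation. As $\cU$ is not polar, we have $2w(c)\leq\infty$ and $2w(c)\geq w(|X|)=q+1$. Hence $m(c)>1/2$.

\subsection{Outward fields}
The following fields are the ones we compare with $X$.

\begin{lemma}\label{lem:E}
Consider finitely many ideals of finite codimension, $\cM$ among them. There is a continuous map $E$ from a punctured neighborhood of the origin to $\C^n$ such that
$$Ef=w_If+o(|I|)\quad\mbox{as }z\to0,$$
for each of these ideals $I$ and each $f\in I$. Here $Ef=\sum E_i\,\partial f/\partial z_i$. In particular $E=z+o(r)$.
\end{lemma}
\begin{proof}
By \cite{Hir} there is a proper modification $\pi$ with non-singular source, which is an isomorphism outside the origin, such that $\pi^{-1}(0)$ is a normal crossings divisor and all our ideals become locally monomial. Cover $\pi^{-1}(0)$ by finitely many charts. In each of them the divisor is $x_1\cdots x_k=0$, we have $|x_i|<1/2$, and $I$ is generated by $x^{b(I)}=\prod_{i\leq k}x_i^{b_i(I)}$. Outside the divisor, put
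$$\widetilde E=\sum_{i\leq k}\frac{\log|x_i|}{\log|x^{b(\cM)}|}\;x_i\frac{\partial}{\partial x_i}.$$
The function $x_i\log|x_i|$ is bounded and the denominator tends to $-\infty$ as $z\to0$. Hence $\widetilde Eu\to0$ for every holomorphic $u$, uniformly on compact subsets of the chart. Moreover
$$\widetilde E\,x^{b(I)}=\frac{\log|x^{b(I)}|}{\log|x^{b(\cM)}|}\,x^{b(I)}=\bigl(w_I+o(1)\bigr)x^{b(I)}.$$
Writing $f=ux^{b(I)}$ we get the required formula for $\widetilde E$. It is preserved by convex combinations, so we glue by a partition of unity.
\end{proof}

\section{The polar curve}\label{sec:polar}
Let $X^{(i)}$ be the list of the $X_j$ with $j\neq i$. The set $\cC_i=\{X^{(i)}=0\}$ is a curve, since the zero of $X$ is isolated. The $i$-th diagonal entry $J_i$ of $\Ad$ is the Jacobian determinant of $X^{(i)}$ with respect to the $z_j$, $j\neq i$.

\begin{lemma}\label{lem:ift}
There is $\varepsilon>0$ with the following property, for any $z$ near the origin such that $J_i=J_i(z)\neq0$. On the ball $\{y;\ y_i=0,\ |y|\leq\varepsilon|J_i|\}$ we have
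$$|X^{(i)}(z+y)-X^{(i)}(z+\tilde y)|\geq\varepsilon|J_i|\,|y-\tilde y|,$$
and the image of this ball contains the ball of center $X^{(i)}(z)$ and radius $\varepsilon^2|J_i|^2$.
\end{lemma}
\begin{proof}
The inverse of the Jacobian matrix at $y=0$ is $O(1/|J_i|)$, and the second derivatives are bounded. Compose the map with this inverse. For small $\varepsilon$, the result differs from the identity by a $1/2$-Lipschitz map on the ball. Both statements follow, after reducing $\varepsilon$.
\end{proof}

\subsection{Choice of the coordinates}
Let $\cU$ be a polar ultrafilter. There is an index $i$ with $|J_i|\geq|c|/n$ along $\cU$. By Lemma \ref{lem:ift} we find $z^*\in\cC_i$ with
\begin{equation}\label{eq:near}
z_i^*=z_i,\qquad |z-z^*|=O(|X|/|J_i|)=o(|c|).
\end{equation}
Recall that $c=O(r)$ and $c=O(|\Ad|)$. So the limits along $\cU$ of the projective classes $[z]$ and $[\Ad(z)]$ are also their limits along a branch of $\cC_i$. Hence only finitely many limits occur when $\cU$ varies.

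A linear change of coordinates conjugates $\Ad$, and it does not affect $c$ or the notion of polar ultrafilter. Let us do a generic one, followed by a rescaling of $z_2,\ldots,z_n$. Writing $J=J_1$, we obtain that along every polar ultrafilter
\begin{equation}\label{eq:generic}
\lim|z_j/z_1|<1\quad(j\geq2),\qquad \Ad=O(|J|).
\end{equation}
We keep these coordinates. For $W\in\C^n$ we put $W'=(W_2,\ldots,W_n)$. The {\em polar curve} is $\cC=\cC_1=\{X'=0\}$.

Let $a(z)$ be the first row of $\Ad(z)$. By the Cayley--Hamilton theorem $\Ad=c\cdot\mathrm{Id}+Q\cdot DX$, with $Q$ holomorphic. Hence, for any vector $W$,
\begin{equation}\label{eq:CH}
a(z)W=c(z)W_1+O\bigl(|DX(z)W|\bigr).
\end{equation}
Assume that $z=z^*+y$ with $z^*\in\cC$ and $y_1=0$. Then $a(z)DX(z)y=y_1\det DX(z)=0$, and Taylor's formula at $z$ gives
\begin{equation}\label{eq:taylor}
a(z)X(z)=J(z)X_1(z^*)+O\bigl(|\Ad(z)|\,|y|^2\bigr).
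\end{equation}

\subsection{Critical branches and their tubes}
\begin{definition}
A branch $\gamma$ of $\cC$ is {\em critical} if along $\gamma$ the function $c$ is not identically zero, the conditions (\ref{eq:generic}) hold, and $JX_1=o(|c|^3)$.
\end{definition}

We give a critical branch a primitive parametrization $\gamma(\sigma)$ with $z_1=\sigma^{e_\gamma}$. Here $e_\gamma$ is its multiplicity. Write $c_\gamma$, $J_\gamma$, $F_\gamma$ for the values of $c$, $J$, $X_1$ at $\gamma(\sigma)$. Note that $c_\gamma=O(|J_\gamma|)$ and that $F_\gamma\neq0$ for small $\sigma\neq0$. Given a small $\delta>0$, the {\em tube} of $\gamma$ is
$$\cT_\gamma=\bigl\{z=\gamma(\sigma)+y;\quad \sigma\neq0,\ y_1=0,\ |y|\leq\varepsilon|J_\gamma|,\ |X'(z)|\leq\delta|c_\gamma|^2\bigr\}.$$
Below, the constants in $O(\cdot)$ do not depend on $\delta$.

By Lemma \ref{lem:ift}, the tube is parametrized by $\sigma$ and by $X'$ in the ball of radius $\delta|c_\gamma|^2$. On it we have
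\begin{equation}\label{eq:y}
|y|=O\bigl(\delta|c_\gamma|^2/|J_\gamma|\bigr)=O(\delta|c_\gamma|).
\end{equation}
It follows that $c=c_\gamma(1+O(\delta))$, $J=J_\gamma(1+O(\delta))$, $\Ad=O(|J_\gamma|)$ and $|z'|<|z_1|=r$ on $\cT_\gamma$. The injectivity in Lemma \ref{lem:ift} shows that a point of a tube determines $\gamma$ and $\sigma$. Thus the tubes cut the sphere $S_r=\{|z|=r\}$ in disjoint solid tori, with boundaries given by $|X'|=\delta|c_\gamma|^2$. Let $\cT$ be the union of the tubes.

\begin{lemma}\label{lem:intube}
If $\cU$ is radial and polar, then $\cT\in\cU$.
\end{lemma}
\begin{proof}
By (\ref{eq:generic}) we have (\ref{eq:near}) with $i=1$. Along $\cU$ the point $z^*$ lies on a fixed branch $\gamma$. The values of $z$, $c$ and $\Ad$ at $z^*$ differ from those at $z$ by $o(|c|)$. Hence $c$ is not identically zero on $\gamma$, and (\ref{eq:generic}) holds along $\gamma$.

Apply (\ref{eq:ultra}) to the ideal $(X_1,\ldots,X_n)$. We get $DX\cdot X=O(|X|^2/r)$. By (\ref{eq:CH}) it follows that
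$$aX=O(|c|\,|X|)+O(|X|^2/r)=o(|c|^3).$$
The error term in (\ref{eq:taylor}) is $O(|X|^2/|J|)=o(|c|^3)$. Hence $JX_1=o(|c|^3)$ along $\gamma$, and $\gamma$ is critical. Finally $z\in\cT_\gamma$, since $|z-z^*|=o(|J|)$ and $|X'(z)|=o(|c|^2)$.
\end{proof}

Put $q_\gamma=\ord_\sigma(J_\gamma F_\gamma)-\ord_\sigma c_\gamma-e_\gamma$. The definition of a critical branch gives $q_\gamma>2\ord_\sigma c_\gamma-e_\gamma>0$.

\begin{lemma}\label{lem:index}
The following holds if $\delta$ is small enough. Let $E$ be given by Lemma \ref{lem:E}, for any family that contains the ideal $I_0=(X_1,\ldots,X_n,c^2)$. Take $r$ small and then $\Lambda_0$ large. The map
$$(\cT_\gamma\cap S_r)\times[0,\Lambda_0]\to\C^n,\qquad(z,\Lambda)\mapsto X(z)+\Lambda E(z)$$
does not vanish on the boundary, and its degree over $0$ is $\pm q_\gamma$.
\end{lemma}
\begin{proof}
By (\ref{eq:taylor}) and (\ref{eq:y}), for small $r$ we have on the tube
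$$J_\gamma F_\gamma=O(\delta^2|c_\gamma|^3),\qquad aX=O(\delta^2|c_\gamma|^3).$$
Since $aX=JX_1+O(|J|\,|X'|)$, we get $X=O(\delta|c_\gamma|^2)$. Lemma \ref{lem:E} for $I_0$ now gives $DX\cdot E=O(\delta|c_\gamma|^2)$. Using (\ref{eq:CH}) and $c_\gamma=O(r)$, we deduce that
$$aE=c_\gamma z_1\,(1+O(\delta)).$$
These constants do not depend on $E$. Only the required smallness of $r$ does.

The linear map $W\mapsto(aW,W')$ has determinant $J\neq0$, so composing with it does not change the degree. For $0\leq\vartheta\leq1$, consider
$$H_\vartheta=\Bigl((1-\vartheta)(J_\gamma F_\gamma+\Lambda c_\gamma z_1)+\vartheta\,(aX+\Lambda aE),\quad X'+\vartheta\Lambda E'\Bigr).$$
Then $H_1$ is our map. The first component of $H_\vartheta$ is
$$O(\delta^2|c_\gamma|^3)+\Lambda c_\gamma z_1(1+O(\delta)).$$
For small $\delta$, it does not vanish when $\Lambda\geq\delta|c_\gamma|^2/2r$. For smaller $\Lambda$, the second component does not vanish on $|X'|=\delta|c_\gamma|^2$, because $|E|\leq2r$. For $\Lambda=0$ the second component vanishes only on $\gamma$, where the first one is $J_\gamma F_\gamma\neq0$. So $H_\vartheta$ has no zeros on the boundary.

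In the coordinates $(\sigma,\Lambda,X')$ we have $H_0=(J_\gamma F_\gamma+\Lambda c_\gamma\sigma^{e_\gamma},X')$. Up to sign, its degree is the difference of the winding numbers of the first component at $\Lambda=0$ and at $\Lambda=\Lambda_0$. This is $q_\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:ultra}}
Assume that every radial ultrafilter is polar, and fix $\delta$ as in Lemma \ref{lem:index}. Put $\lambda(z)=X_i(z)/z_i$, where $i$ is the first index with $|z_i|=r$. For $f\in I$ and $\epsilon>0$, consider the set
$$R(I,f,\epsilon)=\{z;\ |Xf-\lambda w_If|\leq\epsilon|\lambda|\,|I|\}.$$
An ultrafilter containing all these sets is radial, so it contains $\cT$ by Lemma \ref{lem:intube}. Hence finitely many of them have an intersection contained in $\cT$ near the origin. Otherwise these sets, the punctured balls and the complement of $\cT$ would belong to a common ultrafilter.

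Take $E$ as in Lemma \ref{lem:E}, for the ideals of this finite collection together with $\cM$ and $I_0$. If $X(z)+\Lambda E(z)=0$, then $\lambda(z)=-\Lambda(1+o(1))$ and $Xf=-\Lambda Ef$ at $z$. So, for small $r$, such a point $z$ belongs to each set of the collection, and hence to $\cT$.

On $S_r$ the field $E$ has degree one. The field $X$ has degree $\mu=\dim_\C\cO/(X_1,\ldots,X_n)\geq2$. By excision and Lemma \ref{lem:index},
\begin{equation}\label{eq:lower}
\mu-1\leq\sum_{\gamma\ \mathrm{critical}}q_\gamma .
\end{equation}
Let $n_\gamma\geq1$ be the multiplicity of an arbitrary branch $\gamma$ as a component of the complete intersection $X'=0$. For a generic linear form $\ell$ we have
$$\mu=\sum_\gamma n_\gamma\ord_\gamma X_1,\qquad\mu':=\dim_\C\cO/(\ell,X')=\sum_\gamma n_\gamma e_\gamma .$$
On every branch $\ord_\gamma X_1\geq e_\gamma$. On a critical branch $\ord_\gamma J\leq\ord_\gamma c$. Therefore
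$$\sum_{\gamma\ \mathrm{critical}}q_\gamma\leq\sum_{\gamma\ \mathrm{critical}}(\ord_\gamma X_1-e_\gamma)\leq\mu-\mu'\leq\mu-1 .$$
By (\ref{eq:lower}) these are all equalities. Thus $\mu'=1$, and there is a critical branch with $\ord_\gamma J=\ord_\gamma c>0$. But $\mu'=1$ implies that $DX(0)$ has rank $n-1$, so $\Ad(0)\neq0$. This contradicts $\Ad=O(|J|)$ along $\gamma$. Proposition \ref{pro:ultra} and Theorem \ref{th:val} are proved.

\part{Solutions over closed loops}
In this part $n\leq4$, and we fix a radial valuation with $m(c)>1/2$. We prove the following result, which does not need semicompleteness.

\begin{proposition}\label{pro:loops}
Take $f_1,\ldots,f_p\in\cO\setminus\fp$. There is a smooth arc $\beta\subset\C$ whose end points differ by $2\pi i$, and there is a sequence of solutions $Z_l(s)$ of $dZ=X(Z)\,dt$ along closed paths $t=B_le^s$, $s\in\beta$, with $B_l\neq0$, such that $Z_l\to0$ and
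$$f_i(Z_l(s))/C_{i,l}\to e^{-m(f_i)s}\qquad(i=1,\ldots,p)$$
uniformly on $\beta$, for suitable constants $C_{i,l}\neq0$.
\end{proposition}

Let us see that it implies Theorem \ref{th:int}. By (S), each $Z_l$ takes the same value at both ends of $\beta$. Hence $e^{-2\pi i\,m(f_1)}=1$ for any $f_1\in\cO\setminus\fp$. Since $m(\tau)=-1$, we get $m(K^*)=\Z$.

Now assume that $m(Xf-e)=1$. Write $f=g/h$ with $g,h\in\cO$ and $h\notin\fp$. Apply the proposition to $h$ and to $hXg-gXh-eh^2$. After division by a non-zero constant, the function $t\cdot(Xf-e)(Z_l)$ tends uniformly to $1$ on $\beta$. As $\int_\beta ds=2\pi i$, we have $\int(Xf-e)(Z_l)\,dt\neq0$ for large $l$. But this integral is the variation of $f(Z_l)-et$ along $\beta$, which is zero.

\section{Puiseux expansions}
\subsection{Review on valued differential fields}
We consider valued fields of residue characteristic zero with a derivation $\partial$, and we denote by $V$ the valuation ring. The field is {\em monotone} if $\partial f/f\in V$ for all $f\neq0$. In this case the residue field $\kk$ is a differential field. The field has {\em many constants} if each value is the value of a constant. We say that $\kk$ is {\em linearly surjective} if all the non-zero linear differential operators over $\kk$ are surjective on $\kk$. A monotone field is {\em d-henselian} if $\kk$ is linearly surjective and the following holds: a differential polynomial in one variable over $V$ has a zero of positive value whenever its constant term reduces to zero and its linear part does not.

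We use the following results. The numbers refer to \cite{ADH}.
\begin{enumerate}
\item[(F1)] An algebraic extension of a monotone field is monotone (6.3.10).
\item[(F2)] A monotone field with linearly surjective residue field has a spherically complete immediate monotone extension. It is unique up to isomorphism over the field, and it is d-henselian (6.3.6, 6.9.5, 7.0.2, 7.4.3).
\item[(F3)] In a d-henselian field, any differential subfield of $V$ is contained in one that maps onto the residue field (7.1.3 and its proof).
\item[(F4)] (Scanlon \cite{Sca}; see \cite[Section 8.3]{ADH}.) Let $L_0\subset L$ be d-henselian fields with many constants. Assume that the extensions of differential residue fields and of ordered value groups are elementary. Then $L_0\subset L$ is an elementary extension of valued differential fields.
\end{enumerate}

\subsection{Adjunction of constants and of the time}
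Replace $K$ by its algebraic closure, and extend $\nu$, $m$ and $\partial=\tau X$. The value group $\Gamma$ is now divisible and the residue field is still $\C$. By (F1) the field $K$ is monotone. Hence $\partial f/f\equiv\partial g/g$ whenever $f/g\equiv1$. Each non-zero element has a power $f$ with $f/g\equiv1$ for some $g$ in the old field. So (\ref{eq:radial}) still holds.

A {\em linear tower} is a finite chain of differential fields $F_0\subset\cdots\subset F_h$ of the following kind. The field $F_0$ is a finitely generated subfield of $\C$, with the zero derivation. Each $F_{i+1}$ is generated over $F_i$, as a differential field, by a solution of a linear differential equation of positive order, homogeneous or not, with coefficients in $F_i$.

\begin{lemma}\label{lem:L}
The field $K$ has an algebraically closed, spherically complete, monotone extension $L$ with many constants and with value group $\Gamma$, whose residue field $\kk$ has the following properties.
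\begin{enumerate}
\item Every linear differential equation of positive order over $\kk$, homogeneous or not, has a non-zero solution in $\kk$.
\item Every finite subset of $\kk$ is contained in a linear tower inside $\kk$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider an equation $y^{(h)}=\sum_{i<h}a_iy^{(i)}+b$ with $h\geq1$ and $a_i,b\in V$. Adjoin indeterminates $y,\ldots,y^{(h-1)}$ with the Gauss valuation, and extend $\partial$ by means of the equation. The ring $V[y,\ldots,y^{(h-1)}]$ is stable under $\partial$, so the extension is monotone. The value group does not change. The new residue field is generated by a solution of the reduced equation.

Do this successively for all such equations, take the algebraic closure, and repeat the process countably many times. The union satisfies (1). It also satisfies (2), because an algebraic element solves a linear differential equation and each equation has finitely many coefficients. Given $a\neq0$, the equation $y'=-(\partial a/a)y$ has a solution of value zero, and $ay$ is a constant. So there are many constants. Finally we apply (F2). The resulting field is algebraically closed, since it is henselian with algebraically closed residue field and divisible value group.
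\end{proof}

We have $\partial\tau/\tau\equiv1$. Since $L$ is d-henselian, there is $u\equiv0$ in $L$ with
$$\partial u+(\partial\tau/\tau)u+(\partial\tau/\tau-1)=0 .$$
Put $t=\tau(1+u)$ and $\theta=(1+u)\partial$. Then $\theta t=t$, $m(t)=-1$ and $\theta f=t\,Xf$ for $f\in K$. From now on $L$ carries the derivation $\theta$. This changes neither the constants nor the derivation of $\kk$.

By (F3) we can view $\kk$ as a differential subfield of $V$ containing $\C$. The constants form an algebraically closed field, so the constants of value zero form a divisible group. Hence $\nu$ has a multiplicative section $\gamma\mapsto\eta^\gamma$ with constant values. Both $L$ and the Hahn field $\kk((\eta^\Gamma))$, with the derivation acting on the coefficients, are spherically complete immediate monotone extensions of $\kk(\eta^\Gamma)$. By (F2) we may identify them.

Fix a positive element of $\Gamma$ and call it $1$. We get the field of Puiseux series
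$$\cP=\bigcup_{q\geq1}\kk((\eta^{1/q}))\subset L .$$
It is a union of d-henselian fields, by (F2), and it has many constants. An inclusion of non-trivial divisible ordered groups is elementary. Thus (F4) gives
\begin{equation}\label{eq:elementary}
\cP\subset L\mbox{ is an elementary extension.}
\end{equation}

\subsection{The Newton polygon of an operator}
Take $\rho\in L\setminus V$ and a non-zero operator $P=\sum a_i\theta^i$. Divide the polynomial $\sum a_i\rho^i\xi^i$ by a coefficient of least value and reduce it. We obtain the {\em initial polynomial} $\In_\rho P\in\kk[\xi]$, defined up to a scalar. Since $L$ is monotone and $\nu(\rho)<0$, the commutators of $\theta$ with the coefficients do not contribute to it. Hence $\In_\rho$ is multiplicative. The same holds for operators in $\partial$. The next lemma is the usual Newton--Puiseux argument.

\begin{lemma}\label{lem:factor}
Every operator of positive order in $L[\theta]$ is a product of operators of order one.
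\end{lemma}
\begin{proof}
By (\ref{eq:elementary}) it is enough to find a right factor of order one when the $a_i$ belong to $\kk((\eta^{1/q}))$. We are free to substitute $\theta+b$ for $\theta$, with $b\in\cP$, since this is an automorphism of $\cP[\theta]$.

Assume first that the least of the $\nu(a_i)$ is attained at some $i\geq1$. After a division we have $P=\sum_{j\geq0}\eta^{j/q}P_j$, where $P_j\in\kk[\theta]$ and $P_0$ has positive order. By Lemma \ref{lem:L} we solve $Py=0$ term by term, with $y\neq0$. Then $\theta-\theta y/y$ is a right factor.

Otherwise put $\gamma=\max_{i\geq1}(\nu(a_0)-\nu(a_i))/i<0$ and $\rho=\eta^\gamma$. The polynomial $\In_\rho P$ has degree $h\geq1$ and a non-zero constant term. Take a root $b$, of multiplicity $h'$, and substitute $\theta+b\rho$ for $\theta$. The new initial polynomial at $\rho$ vanishes at $0$ with order $h'$. So either we are in the first case, or the new $\gamma$ is strictly bigger and the new $h$ is at most $h'$. If $q\gamma\notin\Z$, then $\In_\rho P$ is a polynomial in $\xi^j$ for some $j\geq2$, and hence $h'<h$. Thus the denominator $q$ grows only finitely many times. An increasing sequence of negative rational numbers with bounded denominators is finite, so we reach the first case.
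\end{proof}

\subsection{The slopes of the variational equation}
Let $A=t\,DX\in M_n(L)$. The non-zero vector $(X_1,\ldots,X_n)$ is annihilated by $\theta-A$. By Lemma \ref{lem:factor}, the simple differential modules over $L$ have rank one. So the line spanned by this vector begins a complete flag that is stable under $\theta-A$. Take a basis of $V^n$ adapted to the flag. We get $G\in\GL_n(V)$ and an upper triangular matrix $T$ such that
\begin{equation}\label{eq:triangular}
\theta G-AG+GT=0,\qquad T_{11}\in V .
\end{equation}
Indeed, $T_{11}$ is a logarithmic derivative. Put $\cJ=\{j;\ T_{jj}\notin V\}$. This set has at most three elements. The {\em slopes} are the numbers $k_j=-m(T_{jj})\geq0$, for $j\in\cJ$.

\begin{lemma}\label{lem:slopes}
We have $k_j<1$ for all $j\in\cJ$, and $\sum_{j\in\cJ}k_j<5/2$.
\end{lemma}
\begin{proof}
By (\ref{eq:triangular}), the matrices $T/t$ and $G^{-1}DX\,G$ have entries in $V$ and are congruent modulo $t^{-1}V$. So are their characteristic polynomials. The non-leading coefficients of the characteristic polynomial of $DX$ belong to $\cM$. Hence $m(T_{jj}/t)>0$ for all $j$, that is, $k_j<1$.

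This proves the lemma unless $n=4$ and $\cJ=\{2,3,4\}$. In that case we compare the third symmetric functions. Since $T_{11}\in V$, we get $T_{22}T_{33}T_{44}/t^3-c\in t^{-1}V$. Therefore $3-\sum k_j\geq\min\{1,m(c)\}>1/2$.
\end{proof}

\begin{lemma}\label{lem:leading}
For $j\in\cJ$ we have $\theta T_{jj}/T_{jj}\equiv k_j$.
\end{lemma}
\begin{proof}
We have $\theta-A=(1+u)(\partial-\tau DX)$, and $\partial-\tau DX$ is defined over $K$. By the cyclic vector theorem, the corresponding module is $K[\partial]/K[\partial]P$ for a monic $P=\sum a_i\partial^i$. Our flag gives a factorization of $P$ over $L$ into factors $\partial-\rho_j$, where $\rho_j+T_{jj}/(1+u)$ is a logarithmic derivative and hence lies in $V$.

Take $j\in\cJ$. By multiplicativity, $\In_{\rho_j}P$ vanishes at $1$. The polynomial $\sum a_i\xi^i$ splits over $K$, so it has a root $g\in K$ with $g/\rho_j\equiv1$. Then $T_{jj}/g\equiv-1$, and we apply (\ref{eq:radial}) to $g$.
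\end{proof}

\section{The choice of the loop}
In the variable $s=\log t$, each slope gives an exponential $\exp\int b_je^{k_js}ds$ with a large constant $b_j$. We need a loop along which no such exponential has an interior minimum of its modulus. For $0<\kappa<1/2$ and $\varphi_0\in\R$, consider the arc
\begin{equation}\label{eq:arc}
s(\varphi)=i(\varphi+\varphi_0)-\kappa^{-1}\log\cos\kappa\varphi,\qquad-\pi\leq\varphi\leq\pi .
\end{equation}
Its end points differ by $2\pi i$. It is a straight segment in the variable $t^\kappa$. We say that a real $C^1$ function on $[-\pi,\pi]$ is {\em descending} if its derivative is negative at each of its zeros. Such a function has at most one zero, and the condition is open in the $C^1$ topology.

\begin{lemma}\label{lem:arc}
Consider at most three triples $(k_j,q_j,b_j)$, with $0\leq k_j<1$, $q_j>0$, $b_j\in\C^*$ and $\sum k_j<5/2$. There are $\kappa$, $\varphi_0$ and $\varphi_1\in\R$ such that all the functions
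$$h_j(\varphi)=\re\bigl(b_je^{iq_j\varphi_1}e^{k_js(\varphi)}s'(\varphi)\bigr)$$
are descending.
\end{lemma}
\begin{proof}
Adding triples with $k_j=0$, we may assume that there are three of them, with $k_1\geq k_2\geq k_3$. Since $s'(\varphi)=ie^{-i\kappa\varphi}/\cos\kappa\varphi$, the function $h_j$ is a positive function times
$$\cos\bigl(\psi_j+(k_j-\kappa)\varphi\bigr),\qquad\psi_j=\arg b_j+\pi/2+k_j\varphi_0+q_j\varphi_1 .$$
We will take $\kappa\neq k_j$. Then $h_j$ fails to be descending exactly when $\psi_j$ belongs to a certain closed arc of $\R/2\pi\Z$ of length $2\pi|k_j-\kappa|$. We call such parameters {\em bad} for $j$.

{\em The case $k_2\leq1/2$ or $k_3\geq1/2$.} The sum $\sum|k_j-\kappa|$ equals $k_1-k_3<1$ at $\kappa=k_2$. If $k_3\geq1/2$, it equals $\sum k_j-3/2<1$ at $\kappa=1/2$. In both situations we can choose $\kappa\in(0,1/2)$, distinct from the $k_j$, with $\sum|k_j-\kappa|<1$. Put $\varphi_0=0$. The values of $\varphi_1$ that are bad for $j$ form a periodic set of density $|k_j-\kappa|$. These three sets do not cover $\R$.

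{\em The case $k_2>1/2>k_3$.} Take $\max\{k_3,k_1/2\}<\kappa<1/2$. The good values of $\psi_3$ form an arc of length $2\pi(1-\kappa+k_3)>3\pi k_3$. So we can fix $\varphi_1$ such that every $\varphi_0\in[0,3\pi]$ is good for $j=3$.

For $j=1,2$, the bad values of $\varphi_0$ form closed intervals of length $2\pi(1-\kappa/k_j)<\pi$. They are repeated with period $2\pi/k_j>2\pi$, so the gaps between them are longer than $\pi$. Hence $[0,3\pi]$ contains an open interval of length $\pi$ that is good for $j=1$. This interval contains a point that is good for $j=2$.
\end{proof}

\section{Construction of the solutions}
\subsection{Realization of the coefficients}
The first statement below is a case of Seidenberg's embedding theorem.

\begin{lemma}\label{lem:realize}
The last field $F_h$ of a linear tower has a differential embedding, over $F_0$, in the field of germs of meromorphic functions of $s$ at $0$. Fix such an embedding, a finite subset of $F_h$ and a piecewise smooth path $\beta$ starting at $0$. There are arbitrarily small $\zeta\in\C$ such that the elements of this subset continue holomorphically along $\zeta+\beta$.
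\end{lemma}
\begin{proof}
The field $F_h$ is finitely generated. Inverting a common denominator, we write it as the fraction field of a finitely generated $F_0$-algebra stable under $\theta$. Take a field embedding $\iota:F_h\to\C$ over $F_0$. The map $f\mapsto\sum\iota(\theta^jf)s^j/j!$ is an injective differential homomorphism. The series converge, because the generators solve a polynomial differential system.

Let $\zeta$ vary in a small disc, on which generators of all the $F_i$ and the given elements converge; a pole at $0$ is avoided by taking $\zeta\neq0$. Assume that the generators of $F_i$ continue holomorphically along $\zeta+\beta$ for $\zeta$ in a non-empty open set. Then each element of $F_i$ continues meromorphically. Locally, it meets a pole only for $\zeta$ in a finite union of arcs. So, after shrinking the open set, the coefficients of the monic equation that defines $F_{i+1}$ are holomorphic along $\zeta+\beta$. The same then holds for its solutions. We conclude by induction, shrinking once more at the end.
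\end{proof}

\subsection{Approximate solutions}\label{ss:approx}
Let us start the proof of Proposition \ref{pro:loops}. Fix an integer $d\geq n+1$ bigger than all the $m(f_i)$. Fix an integer $N$ such that $N\,m(z_j)>d+n+1$ for all $j$. Let $\widetilde X$ and $\tilde f_i$ be the Taylor polynomials of degree $N$ of $X$ and $f_i$. The elements $t$, $z=(z_1,\ldots,z_n)$, $G$ and $T$ satisfy the following conditions in $L$.
\begin{enumerate}
\item[(a)] $\theta t=t$, $t\notin V$ and $t^{d+n+1}z_j^N\in V$ for all $j$.
\item[(b)] $t^{d+n}\bigl(\theta z-t\widetilde X(z)\bigr)\in V^n$.
\item[(c)] $G\in\GL_n(V)$, the matrix $T$ is upper triangular, and both $T/t$ and $t^{d+n}\bigl(\theta G-t\,D\widetilde X(z)G+GT\bigr)$ have entries in $V$.
\item[(d)] $T_{jj}\in V$ for $j\notin\cJ$. For $j\in\cJ$, we have $T_{jj}\notin V$ and $\theta T_{jj}/T_{jj}\equiv k_j$.
\item[(e)] $t^d\tilde f_i(z)\notin V$ and $\theta(\tilde f_i(z))/\tilde f_i(z)\equiv-m(f_i)$ for all $i$.
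\end{enumerate}
These are first order conditions with parameters in $\C$. By (\ref{eq:elementary}) they have a solution in $\cP$, which we denote by the same letters. They survive a truncation at high enough order, since $\theta$ acts on the coefficients. Renaming a root of $\eta$, we may assume that $t,z,G,T$ are Laurent polynomials in $\eta$.

Their coefficients, the complex parameters and the inverse of the leading coefficient of $\det G$ lie in a linear tower. By Lemma \ref{lem:realize} they become germs of functions of $s$, with $\theta=d/ds$. Conditions (a), (d) and (e) give
\begin{gather*}
t=B(\eta)e^s,\qquad T_{jj}=\eta^{-q_j}\bigl(b_je^{k_js}+O(\eta)\bigr)\quad(j\in\cJ),\\
\tilde f_i(z)=\eta^{p_i}\bigl(C_ie^{-m(f_i)s}+O(\eta)\bigr).
\end{gather*}
Here $B\in\C[\eta,\eta^{-1}]$ has a pole at $0$, the $q_j$ are positive integers, $p_i\in\Z$ and $b_j,C_i\in\C^*$.

By Lemma \ref{lem:slopes} we can apply Lemma \ref{lem:arc}. Join $0$ by a segment to the origin of the resulting arc, and apply Lemma \ref{lem:realize} to this path. We obtain a small translate $\beta$ of the arc along which all the coefficients are holomorphic. The functions $h_j$ are still descending on it.

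Now let $\eta$ be a complex number that tends to $0$ with argument $-\varphi_1$, and put $R=|B(\eta)|\to\infty$. On $\beta$, the modulus of $t$ is comparable to $R$, the matrices $G$ and $G^{-1}$ are bounded, $T=O(R)$ and $|z|^N=O(R^{-d-n-1})$.

\subsection{Proof of Proposition \ref{pro:loops}}
We look for a solution of $\theta Z=tX(Z)$ along $\beta$ of the form $Z=z+GY$. The equation becomes
\begin{equation}\label{eq:Y}
\theta Y-TY=\Phi(s,Y),
\end{equation}
where
\begin{align*}
G\Phi={}&\bigl(tX(z)-\theta z\bigr)+\bigl(t\,DX(z)G-\theta G-GT\bigr)Y\\
&+t\bigl(X(z+GY)-X(z)-DX(z)GY\bigr).
\end{align*}
By (a), (b) and (c) we have
$$\Phi(s,0)=O(R^{-d-n}),\qquad\partial\Phi/\partial Y=O(R^{-d-n}+R|Y|).$$

Take $j\in\cJ$. The function $|\eta|^{q_j}\re(T_{jj}\,ds/d\varphi)$ converges to $h_j$ in the $C^1$ topology, so it is descending for small $\eta$. Hence there is a point $s_j\in\beta$, depending on $\eta$, such that $\re\int_{s_j}^sT_{jj}\,ds$ decreases when $s$ moves away from $s_j$ along $\beta$. For $j\notin\cJ$ the function $T_{jj}$ is bounded, and we take any $s_j\in\beta$. In both cases the operator
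$$g\longmapsto\int_{s_j}^s\exp\Bigl(\int_{\varsigma}^sT_{jj}\Bigr)\,g(\varsigma)\,d\varsigma$$
is a right inverse of $\theta-T_{jj}$ on the continuous functions on $\beta$. Its norm, for the supremum norm, is bounded independently of $\eta$. Solving the triangular system from the last row to the first, we get a right inverse $\mathcal G$ of $\theta-T$ of norm $O(R^{n-1})$.

Consider the map $Y\mapsto{\mathcal G}\Phi(\cdot,Y)$ on the ball of radius $R^{-d}$. The image of $0$ is $O(R^{-d-1})$ and the Lipschitz constant is $O(R^{n-d})=O(R^{-1})$. So there is a fixed point for small $\eta$.

We obtain a solution $Z=z+O(R^{-d})$ along the closed path $t=B(\eta)e^s$, and $Z\to0$. Moreover $f_i(Z)-\tilde f_i(z)=O(R^{-d})$, which is $o(|\eta|^{p_i})$ by (e). Hence $f_i(Z)/(C_i\eta^{p_i})\to e^{-m(f_i)s}$ uniformly on $\beta$. This proves Proposition \ref{pro:loops} and Theorem \ref{th:int}.

\part{The separatrix}
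In this part $n\leq4$ and $X$ is semicomplete. We prove

\begin{proposition}\label{pro:final}
There is a non-zero solution $Z(t)$ of $dZ/dt=X(Z)$ that is holomorphic at $t=\infty$ and vanishes there.
\end{proposition}

The image of $Z$ is a separatrix, which gives Theorem \ref{th:sep}. Let $\alpha\geq1$ be the order of $Z$ at infinity. Then $X(Z)=dZ/dt$ has order $\alpha+1<3\alpha$. So the second jet of $X$ is not zero, which gives Theorem \ref{th:jet}.

\section{A formal solution}
\begin{lemma}\label{lem:formal}
The equation $dz/dt=X(z)$ has a non-zero formal solution $\hat z$ with components in $t^{-1}\C[[t^{-1}]]$.
\end{lemma}
\begin{proof}
Take a radial valuation given by Theorem \ref{th:val}, with $K$ the fraction field of $\cO/\fp$. By Theorem \ref{th:int}, the function $m$ is a discrete valuation of $K$ with uniformizer $x=1/\tau$. By (\ref{eq:radial}) we have $m(Xf)\geq m(f)+1$, so $X$ extends to the completion $\widehat K$. We also have $m(X\tau)=0$.

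If $m(a)=0$, Theorem \ref{th:int} gives $m(Xa)\geq2$. Hence
$$m\bigl(X(ax^j)+j\,a\,(X\tau)\,x^{j+1}\bigr)\geq j+2 .$$
So, for $j\neq0$, the derivation $X$ maps the graded piece of degree $j$ bijectively onto that of degree $j+1$. By completeness, each element of $\widehat K$ with $m\geq2$ is the derivative of a unique element with $m\geq1$. It follows that the kernel $k_0\supset\C$ of $X$ in $\widehat K$ is a coefficient field.

The case $j=-1$ gives $f\in K$ with $m(f)=-1$ and $m(Xf-1)\geq1$. By Theorem \ref{th:int} we have in fact $m(Xf-1)\geq2$. Correcting $f$, we get $t\in\widehat K$ with $m(t)=-1$ and $Xt=1$. Thus $\widehat K=k_0((t^{-1}))$ and $X=d/dt$.

The images of $z_1,\ldots,z_n$ form a non-zero formal solution with coefficients in $k_0$. Let $k_1\subset\C$ be the countable field generated by the Taylor coefficients of $X$. The coefficients of our solution generate a countable extension of $k_1$, and we embed it in $\C$ over $k_1$.
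\end{proof}

\section{A convergent solution}
We now work in the field of complex Puiseux series in $1/t$. We put $\theta=t\,d/dt$, and $m=\nu$ is the order. Over this field the operators factor into operators of order one \cite[Chapter 3]{PS}. The vector $X(\hat z)=d\hat z/dt$ is not zero. So we obtain $G$ and $T$ as in (\ref{eq:triangular}), for $A=t\,DX(\hat z)$. Since $m(c(\hat z))\geq1$, the proof of Lemma \ref{lem:slopes} applies without change. For $j\in\cJ$ we have $T_{jj}=b_jt^{k_j}+\cdots$, and now $k_j>0$.

Apply Lemma \ref{lem:arc} with $q_j=k_j$. Then $\varphi_1$ can be absorbed in $\varphi_0$. Moving $\varphi_0$ slightly, we may also assume that $h_j(\pm\pi)\neq0$. Put $t=e^s$ and consider the half strip
$$\Delta=\{s(\varphi)+x;\quad|\varphi|\leq\pi,\ x\geq x_0\}.$$
Let $\cH_p$ be the Banach space of the functions $g$ that are continuous on $\Delta$ and holomorphic in its interior, with finite norm $\sup|t^pg|$.

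Fix an integer $d\geq2n+2$, bigger than the order of $\hat z$, such that $\re T_{jj}(\infty)+d>0$ for $j\notin\cJ$. Truncate $\hat z$, $G$ and $T$ at a high order, and call $z$, $G$, $T$ the results. For $Z=z+GY$ we obtain equation (\ref{eq:Y}) on $\Delta$, with
\begin{equation}\label{eq:Phi}
\Phi(s,0)=O(|t|^{-d-2n-1}),\qquad\partial\Phi/\partial Y=O(|t|^{-d-2n-1}+|t|\,|Y|).
\end{equation}

\begin{lemma}\label{lem:inverse}
Take $p\geq d$. For large $x_0$, the operator $\theta-T_{jj}$ has a right inverse $\cH_{p+1}\to\cH_p$ whose norm is bounded independently of $x_0$.
\end{lemma}
\begin{proof}
Multiplying by $t^p$, we have to find a bounded solution of $\theta y=(T_{jj}+p)y+g$ when $g=O(1/|t|)$. Let $\Psi$ be a primitive of $T_{jj}+p$ with respect to $s$, and put $H=\re\Psi$. We take
$$y(s)=\int^se^{\Psi(s)-\Psi(\varsigma)}g(\varsigma)\,d\varsigma .$$
It is enough to find paths from a fixed base point to $s$ along which $H$ does not increase and $\int|ds|/|t|$ is uniformly bounded. If $j\notin\cJ$, we use horizontal half lines coming from $x=+\infty$.

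Take $j\in\cJ$ and view $H$ as a function of $(x,\varphi)$. As $x\to\infty$, the function $e^{-k_jx}\partial H/\partial\varphi$ tends to $h_j$ in the $C^1$ topology. Hence $H(x,\cdot)$ has a unique maximum point $\varphi(x)$, and it decreases on each side of it. Call {\em ridge} the curve $\varphi=\varphi(x)$. The derivative of $H$ along the ridge, with respect to $x$, is $\re(T_{jj}+p)$. Let us see that it does not change sign for large $x$.

If $h_j$ has no zeros, the ridge is a horizontal side of $\Delta$. There $\re(T_{jj}+p)$ is a finite real combination of real powers of $e^x$, and we are done. Otherwise $\varphi(x)$ tends to the zero of $h_j$, and $\varphi'(x)$ is bounded by the implicit function theorem. At that zero, $b_je^{k_js}s'$ is purely imaginary and not zero. Since $s'=i+\tan\kappa\varphi$ is not real, we get $\re(b_je^{k_js})\neq0$, and we are done again.

We place the base point at $x=+\infty$ on the ridge if $H$ increases with $x$ along it, and at $x=x_0$ otherwise. We follow the ridge up to the abscissa $x$ of $s$, and then we move with $x$ fixed. These paths have the required properties. By Cauchy's theorem the integral defines a holomorphic solution.
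\end{proof}

Let us end the proof of Proposition \ref{pro:final}. The entries of $T$ are $O(|t|)$. Solving from the last row to the first, Lemma \ref{lem:inverse} gives a right inverse ${\mathcal G}:\cH_{d+2n}^n\to\cH_d^n$ of $\theta-T$, bounded independently of $x_0$. Consider $Y\mapsto{\mathcal G}\Phi(\cdot,Y)$ on the unit ball of $\cH_d^n$. By (\ref{eq:Phi}) and since $d\geq2n+2$, both its value at $0$ and its Lipschitz constant are $O(e^{-x_0})$. So it has a fixed point for large $x_0$. We get a solution $Z=z+O(|t|^{-d})$ on $\Delta$. It is not zero and it tends to the origin.

For each $x\geq x_0$ the path $\varphi\mapsto e^{s(\varphi)+x}$ is closed. By (S), the solution $Z$ takes the same values on the two horizontal sides of $\Delta$. Hence it defines a continuous function of $t$ on a punctured neighborhood of infinity, holomorphic outside a half line. By the theorems of Morera and Riemann, it is holomorphic at infinity. This proves Proposition \ref{pro:final}, and with it Theorems \ref{th:sep} and \ref{th:jet}.

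\end{document}
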